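\documentclass{siamltex}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsfonts}

\newcommand{\qed}{\hfill$\Box$}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\cz}{\mathcal{C}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\vp}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\md}{^{(\delta)}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\pf}[1]{\vspace{3mm}\noindent{\sc #1:}\,\,\,}
\newcommand{\hd}[1]{\vspace{3mm}\noindent{\bf #1}\,\,\,}
\newcommand{\st}[1]{\vspace{2mm}\noindent{\em #1}\,\,}

\begin{document}

\title{Optimizing the fractional order pointwise:\\
sharp regularity for Bellman equations\\ with several orders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, the order of a fractional diffusion is a control that may be chosen anew at every point from a compact set $S\subset(0,1]$. This leads to the Bellman equation $\inf_{s\in S}\{(-\Delta)^su+f_s\}=0$. We determine the exact interior regularity of its solutions, in every dimension and for every $S$ with at least two elements. If $a=\min S$, $a'=\inf(S\setminus\{a\})$ and $b=\max S$, then the optimal H\"older--Zygmund exponent is $\max\{2b,\,1+a+a'\}$.

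Smooth data always give classical solutions if and only if $2b<1+a+a'$. In particular, the Evans--Krylov theorem can fail for three orders, and it holds for the interval $S=[a,b]$ precisely when $b-a<1/2$. We apply these results to obtain optimality conditions for a population that adapts its dispersal exponent to its surroundings.

The main step is the optimal regularity for an obstacle problem whose operator has no definite order, and hence no scale invariance.
\end{abstract}

\section{Introduction}

\noindent
Let $\T^n:=\R^n/\Z^n$, let $\cl:=-\Delta$, and let $S\subset(0,1]$ be a compact set with at least two elements. We think of a population whose members diffuse according to the powers $\cl^s$, each member being free to change its exponent $s\in S$ at any place and time. The population is described at time $t$ by a probability measure $m_t$ on $\T^n\times S$, whose first marginal $y_t$ is its spatial distribution. Our starting point is the following adaptive control problem:

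\vspace{3mm}\noindent
{\bf (AP)} \,\,Find the least value of the long-run cost
\begin{equation}\label{cost}
J(m):=\liminf_{T\to\infty}\frac1T\int_0^T\Big(\frac12\int_{\T^n}|\varrho*y_t-y_Q|^2\,dx
+\int_{\T^n\times S}\vp\,dm_t\Big)\,dt
\end{equation}
among all $m=(m_t)_{t\ge0}$ that obey the evolution equation
\begin{equation}\label{state}
\partial_ty_t+\int_S\cl^s\,m_t(\cdot,ds)=0\quad\mbox{in }\,\T^n\times(0,\infty).
\end{equation}

\vspace{2mm}\noindent
Here, $y_Q\in L^2(\T^n)$ is a target, and the even kernel $\varrho\in C^4(\T^n)$ fixes the resolution at which it is to be matched. The penalty $\vp\in C(\T^n\times S)$ satisfies $\sup_s\|\vp(\cdot,s)\|_{C^4}<\infty$. The initial distribution is free.

The use of the fractional order as a control is due to Sprekels and Valdinoci \cite{SV}, who optimized one number $s$, common to all places and times. Related problems with a constant order were studied in \cite{AOS,PV}. The biological motivation of \cite{SV} asks for more: the marine predators observed in \cite{H10} switch between L\'evy and Brownian motion as they pass from one habitat to another. Once such switching is allowed, the scalar optimality condition of \cite{SV} is replaced by the Bellman equation
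\begin{equation}\label{B}
\inf_{s\in S}\big\{\cl^su+f_s\big\}=0,
\end{equation}
and the best order at $x$ should be one that attains the infimum there. For this rule to be meaningful, one would like all of the functions $\cl^su$, $s\in S$, to be continuous. A solution with this property will be called {\em classical}.

We decide when this is the case, and we find the exact regularity of $u$. Put
\begin{equation}\label{gamma}
\begin{split}
&a:=\min S,\qquad a':=\inf\,(S\setminus\{a\}),\qquad b:=\max S,\\
&\gamma(S):=\max\{2b,\;1+a+a'\}.
\end{split}
\end{equation}
Theorems \ref{T:main} and \ref{T:sharp} say that, for smooth data and in every dimension,
\begin{itemize}
\item all solutions to \eqref{B} have interior H\"older--Zygmund regularity of order $\gamma(S)$, and for no $S$ can this exponent be raised;
\item if $2b<1+a+a'$, then all solutions are classical;
\item if $2b\ge1+a+a'$, then $\cl^bu$ is locally bounded but may be discontinuous.
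\end{itemize}
For instance, any two of the exponents $\frac1{10},\frac2{10},\frac7{10}$ give classical solutions, while the three together need not. We are not aware of an earlier example of this phenomenon.

For uniformly elliptic Bellman equations of second order, classical solvability is the theorem of Evans \cite{Ev} and Krylov \cite{Kr}. Its nonlocal version was proved by Caffarelli and Silvestre \cite{CS} and extended in \cite{Se,KL}. In these works, all kernels in the equation are comparable with each other, which excludes \eqref{B}. Silvestre \cite{Si06} proved H\"older continuity, with a small exponent, for operators whose order varies from point to point. Convex equations built from different orders were studied by Cabr\'e, Dipierro and Valdinoci \cite{CDV}, who call them equations of {\em indefinite order}. They bound the gradient and, from one side, the second derivatives of smooth solutions; see also \cite{RTW} for semiconvexity estimates with general kernels. Theorem \ref{T:low} gives such bounds for $\cl^au$ in place of $u$, and for viscosity solutions, whenever the exponents are at least $a>0$.

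If $S$ has two elements, then the law $\cl^b=\cl^{b-a}\cl^a$ turns \eqref{B} into the obstacle problem for $\cl^{b-a}$, and $\gamma(S)=1+a+b$ expresses the optimal regularity theorem of Caffarelli, Salsa and Silvestre \cite{CSS}. We claim no novelty in this case. The same law was exploited in \cite{Si07}, and a closely related problem with two different orders was treated in \cite{CDS}.

For general $S$, we are led to an obstacle problem for an infimum of operators of different orders. The regularity theory of Caffarelli, Ros-Oton and Serra \cite{CRS}, and the optimal estimates of Figalli, Ros-Oton and Serra \cite{FRS}, concern one fixed order and rest on a classification of global solutions. Here, the active order may change from one scale to the next, and we proceed without such a classification. We show that a violation of the optimal growth forces a positive proportion of all dyadic scales to be nondegenerate, and we improve the flatness of the contact set at those scales only. From \cite{CRS,FRS} we borrow the use of convex limits and of cones of monotonicity. The sign lemma and the oscillation argument are adapted from the boundary Harnack method of \cite{CRS,RS19}, and the barrier from \cite{RS17}.

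We proceed in four steps. Section 2 fixes the notion of solution and shows how to factor out the lowest order. Section 3 contains the optimal regularity theorem, and Section 4 the examples that prove its sharpness. In Section 5, we return to {\bf (AP)}.

\section{Analytic setting and results for the lowest order}

\noindent
We write $B_r(x)$ for open balls, $B_r:=B_r(0)$, and $v_\pm:=\max\{\pm v,0\}$. The convolution of $v$ with a standard even mollifier supported in $B_\delta$ is denoted by $v\md$. We fix a radial function $\zeta\in C_c^\infty(B_2)$ with $0\le\zeta\le1$ and $\zeta=1$ in $B_1$. We let $\cl^0$ be the identity and, for $0<s<1$,
$$
\cl^s\phi(x)={\rm P.V.}\int_{\R^n}\big(\phi(x)-\phi(x+y)\big)K_s(y)\,dy,\qquad K_s(y):=c_{n,s}|y|^{-n-2s}.
$$
Since $c_{n,s}$ is comparable to $s(1-s)$, we have
\begin{equation}\label{tail}
\int_{|y|>r}K_s(y)\,dy\ge c(n,\beta)\,r^{-2s}\quad\mbox{for }\,0<s\le\beta<1.
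\end{equation}

Let $\cz^\gamma:=B^\gamma_{\infty,\infty}$ be the H\"older--Zygmund space; it is the usual H\"older space when $\gamma$ is not an integer. We use the following consequence of the lifting property of these spaces \cite{Tr}. If $u\in L^\infty(\R^n)$, $0<s\le1$ and $\gamma>0$, then, in any open set and with the corresponding interior estimates,
\begin{equation}\label{lift}
\cl^su\in\cz^\gamma_{\rm loc}\iff u\in\cz^{\gamma+2s}_{\rm loc},\qquad
\cl^su\in L^\infty_{\rm loc}\ \Longrightarrow\ u\in\cz^{2s}_{\rm loc}.
\end{equation}

In this section, we treat the more general equation
\begin{equation}\label{G}
\inf_{i\in I}\{L_iu+f_i\}=0,\qquad L_i:=\int_{[0,1]}\cl^s\,d\mu_i(s).
\end{equation}
Here, $I$ is any set, the $\mu_i$ are probability measures, and the $f_i$ have a common Lipschitz constant. Up to the sign of $u$, this includes the convex equations of indefinite order in \cite{CDV}.

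Solutions are understood in the viscosity sense. A bounded continuous function $\phi$ {\em touches $u$ from above at} $x_0$ if it is $C^2$ near $x_0$, $\phi\ge u$ in $\R^n$, and $\phi(x_0)=u(x_0)$. A function $u\in C_b(\R^n)$ is a {\em subsolution} in an open set $U$ if $\inf_i(L_i\phi+f_i)(x_0)\le0$ whenever this happens at some $x_0\in U$. Supersolutions are defined symmetrically, and a solution is both. We may also use functions $\phi$ that are unbounded from above, provided the integrals converge, since truncation at a high level increases $L_i\phi(x_0)$. We recall three standard facts (see \cite{FR} for background).

\vspace{2mm}\noindent
{\bf (V1)} \,A function $u\in C_b(\R^n)$ is a supersolution if and only if $L_iu+f_i\ge0$ in the sense of distributions for every $i$. (One implication follows by mollification, the other by inf-convolution.) In this case, $L_iu\md+f_i\md\ge0$ pointwise at distance more than $\delta$ from $\partial U$. Minima and convex combinations of two supersolutions are supersolutions.

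\vspace{2mm}\noindent
{\bf (V2)} \,If a supersolution $u$ in $U$ is not a solution, then $u-q$ is a supersolution for some $q\in C_c(U)$ with $q\ge0$, $q\not\equiv0$. Indeed, if $\phi$ violates the subsolution inequality at $x_0$, take $u-q=\min\{u,\phi+\eps\min\{|x-x_0|^2,1\}-\eps'\}$ with $0<\eps'\ll\eps\ll1$.

\vspace{2mm}\noindent
{\bf (V3)} \,If $u$ is a solution in $U$, and $v\in C_b(\R^n)$ is sufficiently smooth in $U$, then $u-v$ is a solution for the data $f_i+L_iv$. If $v$ vanishes near $\overline U$, then $L_iv$ is smooth in $U$, uniformly in $i$. Thus solutions may be cut off. The class of equations \eqref{G} is also invariant under translations and dilations; a dilation by $r$ replaces $\mu_i$ by a multiple of $r^{-2s}\mu_i$.

\vspace{3mm}
Our first result shows that every solution gains a full derivative over the lowest order.

\begin{theorem}\label{T:low}
Let $0<a<1$. Suppose that all $\mu_i$ are supported in $[a,1]$ and that $F:=\sup_i\|\nabla f_i\|_{W^{1,\infty}(B_1)}<\infty$. If $u$ solves \eqref{G} in $B_1$, then the distribution $z:=\cl^au$ is a Lipschitz continuous and semiconvex function in $B_{1/2}$. More precisely,
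$$
|z|+|\nabla z|\le C(\|u\|_\infty+F),\qquad D^2z\ge-C(\|u\|_\infty+F)\quad\mbox{in }\,B_{1/2},
$$
where $C=C(n,a)$. In particular, $u\in\cz^{1+2a}_{\rm loc}(B_1)$.
\end{theorem}

\hd{Remark:} Suppose that all $\mu_i$ are supported in $[a,b]$ and that a solution $u$ belongs to $\cz^\gamma_{\rm loc}$ for some $\gamma>2b$. Then the functions $L_iu$ are locally equicontinuous, and \eqref{G} holds at every point. Indeed, after a cutoff, $u\md+\eps\min\{|x-x_0|^2,1\}$ plus a constant touches $u$ from above at points that tend to $x_0$ as $\delta\to0$. This gives one inequality, and (V1) gives the other. By Theorem \ref{T:low}, this applies whenever $b-a<1/2$. Theorem \ref{T:sharp}, with $S=[a,b]$, will show that this bound is sharp.

\vspace{3mm}
For the rest of this section, the $\mu_i$ are supported in $[a,1]$, and we put $M_i:=\int\cl^{s-a}d\mu_i(s)$. Formally, $z$ solves
\begin{equation}\label{Red}
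\inf_{i\in I}\{M_iz+f_i\}=0.
\end{equation}
At first, $z$ is only a distribution. The next lemma is a substitute for its subsolution property.

\begin{lemma}\label{L:min}
Let $0<R<R_0\le1$, and let $u$ be a uniformly continuous subsolution to \eqref{G} in $B_{R_0}$. For small $\delta>0$, let $p_\delta\ge0$ be continuous, supported in $\overline{B_R}$, and such that
$$
M_i\big(\cl^au\md-p_\delta\big)+f_i\md\ge0\quad\mbox{in }\,\mathcal D'(B_{R_0-\delta}),\ \mbox{ for all }\,i\in I.
$$
Then $\int p_\delta\,dx\to0$ as $\delta\to0$.
\end{lemma}

\pf{Proof} Fix $R<R_1<R_2<R_0$, and let $\delta$ be small. Let $G$ be the fundamental solution of $\cl^a$, which is a multiple of $|x|^{2a-n}$ or of $\ln|x|$. In all cases, it is a strictly decreasing function of $|x|$. The function $W:=G*p_\delta\md$ is smooth and satisfies $\cl^sW=\cl^{s-a}p_\delta\md$ for $a\le s\le1$.

If $|x|\ge R_2$ and $x^*:=R_1x/|x|$, then $|x-y|^2\ge|x^*-y|^2+(R_2-R_1)^2$ for $y\in B_{R_1}$. Hence $G(x^*-y)\ge G(x-y)+c$ with a fixed $c>0$, and so
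\begin{equation}\label{gap}
\max_{\overline{B_{R_1}}}W\ge\sup_{|x|\ge R_2}W+c\int p_\delta\,dx.
\end{equation}
The function $\Theta:=(4-|x|^2)_+$ satisfies $2\Theta(x)-\Theta(x+y)-\Theta(x-y)\ge2\min\{|y|^2,1\}$ for $x\in B_1$. Thus $\cl^s\Theta\ge c(n)>0$ in $B_1$ for $0<s\le1$. With a large constant $C$, it follows that
$$
\phi:=(u\md)\md-W+C\delta\,\Theta
$$
satisfies $L_i\phi+f_i\ge\delta$ in $B_{R_2}$ for all $i$. Since the $L_i$ annihilate constants, $u-\phi$ cannot attain a global maximum in $B_{R_2}$. But $u-\phi-W\to0$ uniformly as $\delta\to0$, and the assertion follows from \eqref{gap}. \qed

\pf{Proof of Theorem \ref{T:low}} By (V3), we may assume that $u$ has compact support and that $\|u\|_\infty+F\le1$. Fix $v\in\R^n$ with $0<|v|<1/8$. For small $\delta$, put
$$
Z:=\cl^au\md,\qquad\overline Z:=\tfrac12\big(Z(\cdot+v)+Z(\cdot-v)\big),\qquad D:=Z-\overline Z.
$$
Let $d(x):=\frac9{16}-|x|^2$. With a constant $N\ge1$ to be chosen, let $\Psi:=N|v|^2d^{-4}$ in $B_{3/4}$ and $\Psi:=+\infty$ elsewhere. We claim that Lemma \ref{L:min} applies to $p_\delta:=(D-\Psi)_+$.

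By (V1), it suffices to check its hypothesis in the viscosity sense. At points where $p_\delta=0$, this is clear, because $Z-p_\delta\le Z$ and $M_iZ+f_i\md\ge0$. Now let $p_\delta(x)>0$. We have $Z-p_\delta=\overline Z+E$, where $E:=\min\{D,\Psi\}$ equals $\Psi$ near $x$. Since $M_i\overline Z+f_i\md\ge-|v|^2$ at $x$, we only need to show that
\begin{equation}\label{E}
\cl^sE(x)\ge|v|^2\quad\mbox{for }\,0\le s\le1-a.
\end{equation}
This is obvious for $s=0$. For $s>0$, let $r:=\theta d(x)$ with $0<\theta\le1/8$, and split $K_s$ into $K':=\zeta(\cdot/r)K_s$ and $K'':=K_s-K'$. Then
$$
\cl^sE(x)\ge{\rm P.V.}\!\int\big(\Psi(x)-\Psi(x+y)\big)K'(y)\,dy+\Psi(x)\int K''dy-(D*K'')(x).
$$
In $B_{2r}(x)$, we have $|D^2\Psi|\le C\Psi(x)/d(x)^2$. So the first term is at least $-C\theta^2r^{-2s}\Psi(x)$. By \eqref{tail}, the second is at least $c\,r^{-2s}\Psi(x)$. Finally, the kernels $(1-\zeta)K_s$ are bounded in $W^{4,1}(\R^n)$, uniformly in $s$, and scaling yields
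$$
|D*K''|\le|v|^2\,\|u\|_\infty\,\|D^2\cl^aK''\|_{L^1}\le C|v|^2r^{-2s-2-2a}\le C|v|^2r^{-2s-4}.
$$
For a fixed small $\theta$, we obtain $\cl^sE(x)\ge|v|^2r^{-2s}d(x)^{-4}(cN/2-C\theta^{-4})$. This proves \eqref{E} for a large $N=N(n,a)$.

Lemma \ref{L:min} now gives $z-\frac12(z(\cdot+v)+z(\cdot-v))\le N|v|^2d^{-4}$ in $\mathcal D'(B_{3/4})$. Letting $v\to0$, we see that $z+C|x|^2$ is a convex function in $B_{2/3}$. Moreover, $z^{(1/24)}=\cl^au^{(1/24)}$ is bounded by a constant. Hence this convex function is at most $C$ in $B_{5/8}$, by Jensen's inequality, and at least $-C$ somewhere in $B_{1/24}$. These two facts bound it, together with its gradient, in $B_{1/2}$. The last assertion follows from (V3) and \eqref{lift}. \qed

\vspace{3mm}
Once $z$ is known to be continuous, we can pass between \eqref{G} and \eqref{Red}.

\begin{lemma}\label{L:red}
Let $u$ and $z=\cl^au$ be bounded and uniformly continuous in $\R^n$.

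\noindent{\bf (i)} \,\,If $u$ solves \eqref{G} in $B_{R_0}$, where $R_0\le1$, then $z$ solves \eqref{Red} there.

\noindent{\bf (ii)} If $z$ solves \eqref{Red} in $\R^n$, then $u$ solves \eqref{G} in $\R^n$.
\end{lemma}

\pf{Proof} Since $L_iu=M_iz$ as distributions, the two supersolution properties agree.

{\bf (i)}: Otherwise, (V2) provides a supersolution $z-q$ to \eqref{Red}, and the choice $p_\delta=q\md$ contradicts Lemma \ref{L:min}.

{\bf (ii)}: Otherwise, (V2) provides a supersolution $u-q$ to \eqref{G}. Then $\phi:=z\md-\cl^aq\md$ satisfies $M_i\phi+f_i\ge-C\delta$. Let $B_R$ contain the supports of the $q\md$. Outside $B_R$, we have $\cl^aq\md\le0$. At a maximum point of $q\md$, \eqref{tail} gives $\cl^aq\md\ge4\eta$, where $\eta>0$ does not depend on small $\delta$. So, for small $\delta$, the function $z-\phi$ is at most $\eta$ outside $B_R$ and attains a global maximum $\eta'\ge3\eta$ at some $x_0\in B_R$. Hence
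$$
\phi':=\phi+\eta+(\eta'-\eta)\,\zeta(\cdot/R)
$$
touches $z$ from above at $x_0$. By \eqref{tail}, $(M_i\phi'+f_i)(x_0)\ge c\,\eta-C\delta$ for all $i$, with $c=c(n,a,R)>0$. For small $\delta$, this is a contradiction. \qed

\section{Optimal regularity and a growth lemma}

\noindent
We now come to the main result. Recall the notation \eqref{gamma}.

\begin{theorem}\label{T:main}
Suppose that $F:=\sup_{s\in S}\|f_s\|_{C^4(B_1)}<\infty$, and let $u\in C_b(\R^n)$ solve \eqref{B} in $B_1$. Then
\begin{equation}\label{main}
\|\cl^au\|_{C^{1,a'-a}(B_{1/2})}+\|\cl^bu\|_{L^\infty(B_{1/2})}\le C\,(\|u\|_\infty+F),
\end{equation}
where $C=C(n,a,a',b)$, and where the first norm is that of $W^{1,\infty}$ if $a'=a$. Consequently, $u\in\cz^{\gamma(S)}_{\rm loc}(B_1)$. If $2b<1+a+a'$, then $u$ is classical and satisfies \eqref{B} at every point.
\end{theorem}

\hd{Remark:} No continuity of $f_s$ with respect to $s$ is required, and the constant does not depend on the number of orders.

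\vspace{3mm}
The proof rests on an obstacle problem. Fix $0<\sigma\le\beta<1$, as well as numbers
$$
\sigma<\kappa<\kappa'<\min\{1,2\sigma\}.
$$
Constants may depend on these and on $n$. We denote by $\co(H)$ the set of all functions $z\ge0$ with $\|z\|_{W^{1,\infty}(\R^n)}\le H$ and $D^2z\ge-H$ in $B_1$ that have the following property. There are pairs $(s_i,h_i)$, with $s_i\in[\sigma,\beta]$ and $\|\nabla h_i\|_{W^{1,\infty}(B_1)}\le H$, such that $z$ is a supersolution in $B_1$, and a subsolution in $B_1\cap\{z>0\}$, to
\begin{equation}\label{O}
\inf_i\{\cl^{s_i}z+h_i\}=0.
\end{equation}
No bound is imposed on the values of the $h_i$. This makes the class stable under the following rescaling.

Let $z\in\co(1)$, $x_0\in B_{1/2}$, $0<r\le1/4$ and $\lambda\ge r^\kappa$. Suppose that $z(x_0)\le\lambda r$ and that $|\nabla z(x_0+rx)|\le\lambda\max\{1,|x|\}^\kappa$ a.\,e. Then, with a fixed constant $H_0\ge1$,
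\begin{equation}\label{resc}
\widehat z(x):=\zeta(x/2)\,\frac{z(x_0+rx)}{\lambda r}\ \in\ \co(H_0),\qquad D^2\widehat z\ge-\frac r\lambda\ \mbox{ in }B_2.
\end{equation}
Indeed, the new data consist of two terms. The first is $r^{2s_i}h_i(x_0+rx)/(\lambda r)$, whose first two derivatives are bounded since $r^{2\sigma}\le\lambda$. The second is $\cl^{s_i}$ applied to a function that vanishes in $B_2$ and is at most $C|x|^{1+\kappa}$. Its first two derivatives are bounded in $B_1$ since $\kappa<2\sigma$.

We also need a linearized form of \eqref{O}. For $z\in\co(H)$, $e\in\R^n$ and small $\tau>0$, let
$$
g_\tau:=\tau^{-1}\big(z-z^{(\tau^2)}(\cdot-\tau e)\big).
$$
This differs from the difference quotient by at most $H\tau$, so that $g_\tau\to\partial_ez:=e\cdot\nabla z$ boundedly and a.\,e. Moreover, $z>0$ wherever $g_\tau>0$. If $\phi$ touches $g_\tau$ from above at $x_0\in B_{3/4}$, and if $g_\tau(x_0)>0$, then $\tau\phi+z^{(\tau^2)}(\cdot-\tau e)$ touches $z$ from above there. From \eqref{O} and (V1), we infer that
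\begin{equation}\label{lin}
\inf_{\sigma\le s\le\beta}\cl^s\phi(x_0)\le H(|e|+\tau).
\end{equation}
The next two lemmas follow from \eqref{lin}.

\begin{lemma}\label{L:sign}
There is a constant $C_0$ with the following property. Let $z\in\co(H)$, $e\ne0$, $0<\rho\le1/4$ and $\eta\ge H|e|\rho^{2\sigma}$. If
$$
\partial_ez\le\eta\,(1+|x|/\rho)^{\kappa'}\ \mbox{ a.\,e. in }\R^n,\qquad
\rho^{-n}\int_{B_{2\rho}}(\partial_ez)_-\,dx\ge C_0\,\eta,
$$
then $\partial_ez\le0$ a.\,e. in $B_\rho$.
\end{lemma}

\pf{Proof} For small $\tau$, the function $g:=g_\tau$ satisfies the first inequality with $2\eta$ in place of $\eta$, and the second with $C_0/2$ in place of $C_0$. Suppose that $g>0$ somewhere in $B_\rho$, and let $\xi(x):=3(1-\zeta(x))(1+|x|)^{\kappa'}$. Then $g-\eta\xi(\cdot/\rho)$ attains a positive global maximum $\eta'$ at some $x_0\in B_{2\rho}$. Since $g(x_0)>0$, the function $\phi:=\eta'+\eta\xi(\cdot/\rho)-g_-$ is smooth near $x_0$, and it touches $g$ from above. As $\kappa'<2\sigma$, we have, for $\sigma\le s\le\beta$ and large $C_0$,
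$$
\cl^s\phi(x_0)\ge\rho^{-2s}\Big(c\,\rho^{-n}\int_{B_{2\rho}}g_-\,dx-C\eta\Big)\ge2\eta\rho^{-2\sigma}\ge2H|e|.
$$
This contradicts \eqref{lin}. Hence $g_\tau\le0$ in $B_\rho$, and we let $\tau\to0$. \qed

\begin{lemma}\label{L:bar}
Let $z\in\co(H)$, $x_*\in B_{1/2}$, $|\nu|=1$ and $\alpha,\rho_*\in(0,1)$. Suppose that $z(x_*+y)=0$ whenever $|y|<\rho_*$ and $y\cdot\nu+|y|^{1+\alpha}\le0$. Then $|\nabla z(x_*+y)|\le C|y|^\sigma$ a.\,e., where $C$ depends also on $H$, $\alpha$ and $\rho_*$.
\end{lemma}

\pf{Proof} Decreasing $\alpha$ weakens the hypothesis. So we may assume that, with $\eps:=\alpha\sigma/2$, we have $\sigma+\eps<1$ and $(1+\alpha)(\sigma+\eps)<2\sigma$. We use the classical formula, valid for $y\cdot\nu>0$ and $0<p<2s$,
$$
\cl^s(y\cdot\nu)_+^p=c(s,p)\,(y\cdot\nu)^{p-2s},\qquad c(s,p):=\tfrac1\pi\,\Gamma(1+p)\,\Gamma(2s-p)\sin\big(\pi(s-p)\big).
$$

Let $\ell(y):=y\cdot\nu+|y|^{1+\alpha}$. Fix $\rho\le\min\{\rho_*,1/4\}$ so small that $\frac12\le|\nabla\ell|\le2$ and $\ell_+^\eps\le\frac12$ in $B_{2\rho}$. Let $y\in B_\rho$ satisfy $d:=\ell(y)>0$, and note that $|y|\ge d/2$. Put $\ell_0(\xi):=d+\nabla\ell(y)\cdot\xi$. Then $0\le\ell(y+\xi)-\ell_0(\xi)\le C|\xi|^{1+\alpha}$ for all $\xi$. For $|\xi|\le d/4$, this difference is at most $Cd^{\alpha-1}|\xi|^2$, while $\ell_0(\xi)\ge d/2$. Hence, for $p\in\{\sigma,\sigma+\eps\}$,
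$$
\big|\ell(y+\xi)_+^p-\ell_0(\xi)_+^p\big|\le
\begin{cases}Cd^{p+\alpha-2}|\xi|^2&\mbox{if }|\xi|\le d/4,\\ C|\xi|^{(1+\alpha)p}&\mbox{if }|\xi|>d/4.\end{cases}
$$
Integrating against $K_s$, we find that $\Phi_0:=\ell_+^\sigma-\ell_+^{\sigma+\eps}$ satisfies, uniformly in $s\in[\sigma,\beta]$,
$$
\cl^s\Phi_0(y)=d^{\sigma-2s}\Big(|\nabla\ell(y)|^{2s}\big(c(s,\sigma)-c(s,\sigma+\eps)\,d^\eps\big)+O(d^{2\eps})\Big).
$$
If $s\le\sigma+\eps/2$, then $c(s,\sigma)\ge0$ and $c(s,\sigma+\eps)\le-c<0$. If $s\ge\sigma+\eps/2$, then $c(s,\sigma)\ge c>0$. In both cases, $\cl^s\Phi_0(y)\ge c\,d^{\eps-\sigma}$ for small $d$, and this tends to $+\infty$ as $d\to0$.

Now let $\Phi(y):=(\Phi_0(y))_++1-\zeta(2y/\rho)$. The functions $\cl^s(\Phi-\Phi_0)$ are uniformly bounded in $B_\rho$. So there is $d_0>0$ such that $\cl^s\Phi\ge1$ in $V:=B_\rho\cap\{0<\ell<d_0\}$ for all $s\in[\sigma,\beta]$. At every $y\notin V$, either $z(x_*+y)=0$ or $\Phi(y)\ge c>0$. Therefore, for $|e|=1$ and a large constant $K$, a positive supremum of $g_\tau(x_*+\cdot)-K\Phi$ would be attained in $V$, contrary to \eqref{lin}. Thus $\partial_ez(x_*+y)\le K\Phi(y)\le C|y|^\sigma$. \qed

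\vspace{3mm}
We can now prove the growth lemma, on which the optimal exponent depends.

\begin{lemma}\label{L:growth}
There is a constant $C$ such that, if $z\in\co(1)$ vanishes at $x_0\in B_{1/2}$, then $|\nabla z(x)|\le C|x-x_0|^\sigma$ for a.\,e. $x\in\R^n$.
\end{lemma}

\pf{Proof} Assume the contrary. Then there are $z_j\in\co(1)$, zeros $x_j\in B_{1/2}$ of $z_j$, and radii $r_j>0$ such that
$$
P_j(r):=\sup_{\lambda\ge1}\lambda^{-\kappa}\|\nabla z_j\|_{L^\infty(B_{\lambda r}(x_j))}
$$
satisfies $P_j(r_j)\ge j^2r_j^\sigma$. The function $P_j\le1$ is nondecreasing, and $r^{-\kappa}P_j(r)$ is nonincreasing; in particular, $P_j$ is continuous. Let $R_j$ be the smallest $R>r_j$ with $P_j(R)=jR^\sigma$. Then $R_j\to0$. Let $w_j\in\co(H_0)$ be the rescaling \eqref{resc} of $z_j$ at $x_j$, with $r=R_j$ and $\lambda=P_j(R_j)$. We have $w_j(0)=0$, and $D^2w_j\ge-1/j$ in $B_2$.

For $0<\rho\le1$, put $M_j(\rho):=\|\nabla w_j\|_{L^\infty(B_\rho)}$ and
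\begin{equation}\label{N}
N_j(\rho):=\frac{P_j(R_j\rho)}{P_j(R_j)}=\max\Big\{\rho^\kappa,\ \sup_{\rho\le R\le1}(\rho/R)^\kappa M_j(R)\Big\}.
\end{equation}
This function is nondecreasing, and $N_j(1)=1$. With $\eps_j:=r_j/R_j$, the choice of $R_j$ gives
\begin{equation}\label{low}
N_j(\rho)\ge\rho^\sigma\ \mbox{ for }\,\eps_j\le\rho\le1,\qquad N_j(\eps_j)\ge j\,\eps_j^\sigma.
\end{equation}
In particular, $\eps_j\to0$. By \eqref{N}, we also have, for every $\rho\le1$,
\begin{equation}\label{up}
|\nabla w_j(x)|\le H_0\,N_j(\rho)\,(1+|x|/\rho)^\kappa\quad\mbox{a.\,e. in }\,\R^n.
\end{equation}
In what follows, $j$ is large, and no constant depends on $j$.

\st{Step 1: many scales are good.} Let $\rho_k:=2^{-k}$. We call $k\ge0$ {\em good} (for $w_j$) if $N_j(\rho_k)\le2M_j(\rho_k)$. If $k$ is not good, then \eqref{N} yields
$$
N_j(\rho_{k+1})\le\max\{2^{-\kappa}N_j(\rho_k),M_j(\rho_k)\}=2^{-\kappa}N_j(\rho_k).
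$$
Comparison with \eqref{low} shows that
\begin{equation}\label{count}
\mbox{if $\rho_k\ge\eps_j$, then at least $(1-\sigma/\kappa)k$ of the indices $0,\dots,k-1$ are good.}
\end{equation}
Every convex function $v$ in $B_{2\rho}$ obeys $\|\nabla v\|_{L^\infty(B_\rho)}\le C\rho^{-n}\int_{B_{2\rho}}|\nabla v|$. We apply this to $w_j+|x|^2/(2j)$ and use $N_j(\rho)\ge\rho$ to obtain
\begin{equation}\label{mass}
\rho_k^{-n}\int_{B_{2\rho_k}}|\nabla w_j|\,dx\ge c_1N_j(\rho_k)\quad\mbox{for every good }k,
\end{equation}
with a constant $c_1>0$.

\st{Step 2: the limiting contact set has interior points.} Along a subsequence, $w_j\to w$ uniformly in $\R^n$. The limit is nonnegative and convex in $B_2$, so that $\Lambda:=B_1\cap\{w=0\}$ is convex and contains $0$. Suppose that $\Lambda$ has empty interior. After a rotation, it then lies in the hyperplane $\{x\cdot e_n=0\}$.

Consider all pairs $(s,h)$ that are limits, along some subsequence and uniformly in $B_1$, of pairs occurring in the equations \eqref{O} for the $w_j$. We claim that $w$ solves \eqref{O}, for this family, in the whole of $B_1$. It is a supersolution by (V1). Now let $\phi$ touch $w$ from above at $x'\in B_1$. Adding a small multiple of $\min\{|x-x'|^2,1\}$, we may assume that the contact is strict.

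If $w(x')>0$, then $w_j-\phi$ has global maxima at points $x_j'\to x'$ where $w_j>0$. Hence there are pairs $(s_j,h_j)$ for $w_j$ with $\cl^{s_j}\phi(x_j')+h_j(x_j')\le1/j$. This bounds $h_j$ from above. Testing $\cl^{s_j}w_j+h_j\ge0$ against a fixed bump function bounds it from below. A subsequence therefore converges to a pair $(s,h)$ with $\cl^s\phi(x')+h(x')\le0$.

If $w(x')=0$, then $\phi\ge0$ has a minimum at $x'$. So, for small $\eps>0$, the function $w-\phi+\eps(x\cdot e_n)\zeta$ has a positive global maximum. It is attained at points with $x\cdot e_n>0$ that tend to $x'$ as $\eps\to0$. The previous case applies at these points, and letting $\eps\to0$ proves the claim.

Theorem \ref{T:low}, with $a=\sigma$, now shows that $w$ is $C^{1,\kappa}$ near $0$, whence $w\le C|x|^{1+\kappa}$. By semiconvexity and $w_j\ge0$, we have $M_j(R)\le R^{-1}\sup_{B_{2R}}w_j+R/j$ for $R\le1$. So \eqref{N} gives $\limsup_jN_j(\rho)\le C\rho^\kappa$ for every $\rho$. For small $\rho$, this contradicts \eqref{low}.

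\st{Step 3: a cone of monotonicity.} By Step 2, after a rotation, $\Lambda$ contains a ball $B_{3\delta}(\overline x)$ with $\overline x=-|\overline x|e_n\ne0$. For a.\,e. $x\in B_\delta$ and all $e\in B_{2\delta}(\overline x)$, we have $x+e\in\Lambda$, and semiconvexity gives
$$
\partial_ew_j(x)\le w_j(x+e)+1/j\le\omega_j:=\|w_j-w\|_\infty+1/j.
$$
Consequently, for every $e\in B_\delta(\overline x)$,
\begin{equation}\label{almost}
\partial_ew_j\le-\delta|\nabla w_j|+\omega_j\quad\mbox{a.\,e. in }\,B_\delta.
\end{equation}

By \eqref{count}, there are arbitrarily large indices $k_0$ that are good for infinitely many $j$. We take one of them, pass to the corresponding subsequence, and put $\rho:=\rho_{k_0}<\delta/2$ and $\eta:=H_0(\rho/\delta)^{\kappa'}$. The pointwise hypothesis of Lemma \ref{L:sign} holds outside $B_\delta$ since $|\nabla w_j|\le H_0$, and in $B_\delta$ as soon as $\omega_j\le\eta$. Moreover, by \eqref{mass} and \eqref{almost},
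$$
\rho^{-n}\int_{B_{2\rho}}(\partial_ew_j)_-\,dx\ge c_1\delta\rho^\kappa-C\omega_j.
$$
Since $\kappa<\kappa'$, this exceeds $C_0\eta$ if first $k_0$ and then $j$ are large. Hence $\partial_ew_j\le0$ in $B_\rho$ for all $e\in B_\delta(\overline x)$. With $A:=1/\delta$, it follows that
\begin{equation}\label{cone}
|\nabla w_j|\le A\,\partial_nw_j\quad\mbox{a.\,e. in }\,B_{\rho_{k_0}}.
\end{equation}

\st{Step 4: the direction of the gradient improves at every good scale.} Fix $l\in\{1,\dots,n-1\}$. We find $\theta\in(0,1/4)$ and $k_1>k_0$, independent of $j$, and nested closed intervals $I_k$, $k\ge k_0$, such that
\begin{equation}\label{int}
(\min I_k)\,\partial_nw_j\le\partial_lw_j\le(\max I_k)\,\partial_nw_j\quad\mbox{a.\,e. in }\,B_{\rho_k},
\end{equation}
and such that $|I_k|=(1-\theta)|I_{k-1}|$ whenever $k\ge k_1$ is good. We start with $I_{k_0}:=[-A,A]$, and we put $I_k:=I_{k-1}$ if $k<k_1$ or if $k$ is not good.

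Let $k\ge k_1$ be good, and write $\rho:=\rho_k$, $N:=N_j(\rho)$, $I_{k-1}=[p,q]$ and $d:=q-p$. In $B_{2\rho}$, the functions $q\,\partial_nw_j-\partial_lw_j$ and $\partial_lw_j-p\,\partial_nw_j$ are nonnegative, and their sum is $d\,\partial_nw_j$. Suppose that the first has the larger integral over $B_{2\rho}$; the other case is symmetric. Put $e:=e_l-(q-\theta d)e_n$. By \eqref{mass} and \eqref{cone},
$$
\rho^{-n}\int_{B_{2\rho}}(\partial_ew_j)_-\,dx\ge\Big(\frac12-\theta\Big)d\,\rho^{-n}\int_{B_{2\rho}}\partial_nw_j\,dx\ge C_0\eta,\qquad\eta:=\frac{c_1\,dN}{4AC_0}.
$$

We check the other hypotheses of Lemma \ref{L:sign}. For $x\in B_{\rho_{k_0}}$, let $i\ge0$ be the least integer with $x\in B_{\rho_{k-1-i}}$. Then $2^i\le1+|x|/\rho$. The interval $I_{k-1-i}$ contains $[p,q]$ and has length at most $(1-\theta)^{-i}d$. Hence \eqref{int} and \eqref{up} give
$$
\partial_ew_j(x)\le\big((1-\theta)^{-i}-1+\theta\big)\,d\,\partial_nw_j(x)\le\omega(\theta)\,dN\,(1+|x|/\rho)^{\kappa'},
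$$
where
$$
\omega(\theta):=H_0\sup_{i\ge0}\big((1-\theta)^{-i}-1+\theta\big)\,2^{-(\kappa'-\kappa)i}\to0\quad\mbox{as }\,\theta\to0.
$$
We fix $\theta$ so small that $\omega(\theta)\le c_1/(4AC_0)$ and $1-\theta>2^{\kappa-\kappa'}$. Since $dN\ge2A(1-\theta)^k\rho^\kappa$, we can then fix $k_1$ so large that
$$
\eta\ge H_0(1+A)\,(\rho/\rho_{k_0})^{\kappa'}\quad\mbox{whenever }\,k\ge k_1.
$$
This gives the pointwise hypothesis outside $B_{\rho_{k_0}}$, and also $\eta\ge H_0|e|\rho^{2\sigma}$. Lemma \ref{L:sign} thus yields \eqref{int} with $I_k:=[p,q-\theta d]$.

\st{Step 5: conclusion.} By \eqref{count}, there is $\alpha\in(0,1)$ such that $|I_k|\le C\rho_k^\alpha$ as long as $\rho_k\ge\eps_j$. Choose a point $\nu_l\in\bigcap_kI_k$ for each $l$, and put $\widetilde\nu:=(\nu_1,\dots,\nu_{n-1},1)$. Then
$$
|\nabla w_j-\widetilde\nu\,\partial_nw_j|\le C\rho_k^\alpha\,\partial_nw_j\quad\mbox{a.\,e. in }\,B_{\rho_k},\quad\mbox{if }\,\eps_j\le\rho_k\le\rho_{k_0}.
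$$
Given $x\in B_{\rho_{k_0}}$, we use the smallest $\rho_k>\max\{|x|,\eps_j\}$. If $x\cdot\widetilde\nu\le-C(|x|+\eps_j)^{1+\alpha}$, with a suitable $C$, then $w_j$ is nonincreasing in the direction $x$ in $B_{\rho_k}$. In this case, $0\le w_j(x)\le w_j(0)=0$.

Let $\nu:=\widetilde\nu/|\widetilde\nu|$ and $x_*:=-\eps_j\nu$. If $y\cdot\nu+|y|^{1+\alpha/2}\le0$, then
$$
(x_*+y)\cdot\widetilde\nu\le-\eps_j-|y|^{1+\alpha/2}\le-C(|y|+2\eps_j)^{1+\alpha},
$$
provided that $j$ is large and $|y|<\rho_*$, with $\rho_*>0$ independent of $j$. So $w_j(x_*+y)=0$ for these $y$, and Lemma \ref{L:bar} gives $M_j(R)\le C(R+\eps_j)^\sigma$ for $R\le1$. By \eqref{N}, $N_j(\eps_j)\le C\eps_j^\sigma$. This contradicts \eqref{low}. \qed

\pf{Proof of Theorem \ref{T:main}} We first show that
\begin{equation}\label{obst}
\|z\|_{C^{1,\sigma}(B_{1/4})}\le C\quad\mbox{for every }\,z\in\co(1).
\end{equation}
For $x\in B_{1/4}$, let $d:=\min\{1/4,{\rm dist}(x,\{z=0\})\}$. By Lemma \ref{L:growth}, or trivially if $d=1/4$,
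\begin{equation}\label{pt}
z(x)\le Cd^{1+\sigma},\qquad|\nabla z(y)|\le C(d+|y-x|)^\sigma\quad\mbox{for a.\,e. }y.
\end{equation}
If $d>0$, we use \eqref{resc} at $x$, with $r=d$ and $\lambda=Cd^\sigma$. The function $\widehat z$ is positive in $B_1$, so it solves an equation \eqref{O} there. Theorem \ref{T:low} and \eqref{lift} bound it in $C^{1,\sigma}(B_{1/4})$. Hence $|\nabla z(x)-\nabla z(y)|\le C|x-y|^\sigma$ for $|x-y|<d/4$. For $|x-y|\ge d/4$, the same inequality follows a.\,e. from \eqref{pt}. This proves \eqref{obst}.

Now let $u$ be as in the theorem, with $\|u\|_\infty+F\le1$, and put $\sigma:=a'-a$, $\beta:=b-a<1$. By Theorem \ref{T:low}, $u\in\cz^{1+2a}_{\rm loc}(B_1)$. We multiply $u$ by a cutoff function that equals $1$ in $B_{7/8}$ and has compact support in $B_1$. This changes $\cl^su$ and the data in $B_{3/4}$ by uniformly smooth functions. We may thus assume that $\widetilde z:=\cl^au$ is bounded and uniformly continuous in $\R^n$, and Lipschitz continuous and semiconvex in $B_{3/4}$, with controlled constants. Semiconvexity gives $\cl^bu=\cl^\beta\widetilde z\le C$ in $B_{1/2}$, while $\cl^bu\ge-f_b$ by (V1). This proves \eqref{main} if $\sigma=0$.

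Let $\sigma>0$. Choose $\chi\in C_c^\infty(B_{3/4})$ with $\chi\ge0$ and $\chi=1$ in $B_{2/3}$, and put $z:=\chi\,(\widetilde z+f_a)\ge0$. By Lemma \ref{L:red}(i) and (V3),
$$
\min\Big\{z,\ \inf_{s\in S\setminus\{a\}}\big(\cl^{s-a}z+h_s\big)\Big\}=0\quad\mbox{in }\,B_{5/8},
$$
where the functions $h_s:=f_s+\cl^{s-a}\big((1-\chi)\widetilde z-\chi f_a\big)$ are uniformly bounded in $W^{2,\infty}(B_{5/8})$. The exponents $s-a$ lie in $[\sigma,\beta]$. So, after a translation, a dilation and division by a constant, \eqref{obst} applies around every point of $B_{1/2}$. This proves \eqref{main}. The other assertions follow from (V3), \eqref{lift} and the remark after Theorem \ref{T:low}. \qed

\section{Sharpness and two examples}

\noindent
We now show that Theorem \ref{T:main} cannot be improved for any set of orders.

\begin{theorem}\label{T:sharp}
Let $n\ge1$, and let $S\subset(0,1]$ be compact with at least two elements. There are smooth functions $f_s$, with $\sup_{s\in S}\|f_s\|_{C^k(\R^n)}<\infty$ for every $k$, and a solution $u$ to \eqref{B} in $\R^n$, with the following properties:

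\noindent{\bf (i)} \,\,For no $\gamma>\gamma(S)$ is $u$ of class $\cz^\gamma$ in a neighborhood of the origin.

\noindent{\bf (ii)} If $2b\ge1+a+a'$, then $\cl^bu$ has no continuous representative in any neighborhood of the origin.
\end{theorem}

\vspace{3mm}
Before the proof, we record a version of Perron's method and give two examples. The solution in the theorem is assembled from infinitely many copies of one of them.

\begin{lemma}\label{L:per}
Consider \eqref{G} in $\R^n$. Suppose that the supersolutions have a common lower bound, and that some $\psi\in C_b^2(\R^n)$ satisfies $L_i\psi+f_i\ge1$ for all $i$. Then there is a least supersolution, and it is a Lipschitz continuous solution.
\end{lemma}

\pf{Proof} Let $Z$ be the pointwise infimum of all supersolutions; it is bounded. Let $F$ be a Lipschitz constant of the $f_i$, and let $v\in\R^n$. If $V$ is a supersolution, then so is $(V(\cdot+v)+F|v|\psi)/(1+F|v|)$. Hence $(1+F|v|)Z\le Z(\cdot+v)+F|v|\psi$, and $Z$ is Lipschitz continuous. By Lindel\"of's theorem, $Z$ is the limit of a decreasing sequence of supersolutions. So it is a supersolution by (V1), and a solution by (V2). \qed

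\vspace{3mm}
Let $\sigma:=a'-a\ge0$, $\beta:=b-a$ and $S':=\{s-a:s\in S,\ s\ne a\}$. For $0<s\le\beta$, put $w_s(x):=(1-|x|^2)_+^{1+s}$. By \cite{Dy}, we have in $B_1$
$$
\cl^sw_s=P_s:=\lambda_s\Big(1-\Big(1+\frac{2s}n\Big)|x|^2\Big),\qquad\lambda_s:=\frac{4^s\,\Gamma(2+s)\,\Gamma(\frac n2+s)}{\Gamma(\frac n2)}.
$$
The function $\cl^sw_s$ is continuous in $\R^n$. Outside $\overline{B_1}$, it equals $-K_s*w_s$ and so increases with $|x|$. We define
$$
\psi:=N_0\,\zeta(\cdot/2),\qquad h_s:=-\zeta P_s+(1-\zeta)N_1.
$$
By \eqref{tail}, we can choose $N_0$ such that $\cl^s\psi\ge\lambda_s+1$ in $B_2$ for all $s\in(0,\beta]$. For a large $N_1$, we have $h_s\ge-P_s(e_1)$ outside $B_1$, and therefore
\begin{equation}\label{two}
\min\{w_s,\ \cl^sw_s+h_s\}=0,\qquad\cl^s\psi+h_s\ge1\quad\mbox{in }\,\R^n.
\end{equation}
The $h_s$ are smooth, uniformly in $s$. By a {\em block} with parameters $(s,N)$, we mean a solution $Z$, with $0\le Z\le\psi$, to
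\begin{equation}\label{three}
\min\{Z,\ \cl^sZ+h_s,\ \cl^\beta Z+N\}=0\quad\mbox{in }\,\R^n.
\end{equation}

\hd{Example 1.} Let $2\beta<1+s$. Then $\cl^\beta w_s$ is bounded. By \eqref{two}, $w_s$ is a block for all large $N$, and the third entry in \eqref{three} is never active. It does not belong to $\cz^\gamma$ for any $\gamma>1+s$.

\hd{Example 2.} Fix $N_2$ such that $\cl^\beta\psi\ge1-N_2$ in $\R^n$ and $K_\beta*\psi\le N_2/2$ outside $B_{9/2}$. Suppose that
\begin{equation}\label{big}
N_2\le N<\int w_s(y)\,K_\beta(e_1-y)\,dy\le+\infty.
\end{equation}
Lemma \ref{L:per}, applied with $\psi+1$, shows that the least supersolution $Z$ to \eqref{three} is a solution. Since $\psi$ is a supersolution, $Z$ is a block. We claim that
\begin{equation}\label{dip}
\mbox{the inequality }\,\cl^\beta Z\ge-N/2\,\mbox{ fails in }\,\mathcal D'(B_5).
\end{equation}

Otherwise, by the choice of $N_2$, it holds in $\R^n$. For $0<\delta\ll\eps<1$, the smooth function $W:=(1-\eps)w_s\md+\eps\psi\ge0$ satisfies $\cl^sW+h_s\ge0$. Hence $(1-\tau)Z+\tau W$ is a supersolution to \eqref{three} for small $\tau>0$. Minimality gives $Z\le W$ and, in the limit, $Z\le w_s$.

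If $w_s-Z$ had a positive maximum $\eta$, attained at $x_0\in B_1$, then $w_s-\eta\zeta$ would touch $Z$ from below at $x_0$. This is impossible, because
$$
\big(\cl^s(w_s-\eta\zeta)+h_s\big)(x_0)=-\eta\,\cl^s\zeta(x_0)<0.
$$
Thus $Z=w_s$. But \eqref{big} and Fatou's lemma give $\cl^\beta w_s<-N$ at the points outside $\overline{B_1}$ that are close to $e_1$. This contradiction proves \eqref{dip}.

After division by $N$, the example has a small datum $h_s/N$, yet its highest order term still oscillates by $1/2$. This is the source of the discontinuity.

\pf{Proof of Theorem \ref{T:sharp}} For $j\ge1$, let $x_j:=2^{-j-2}e_1$ and $r_j:=2^{-j}/100$. The balls $B_{6r_j}(x_j)$ have disjoint closures. Choose $\chi_j\in C_c^\infty(B_{6r_j}(x_j))$ with $0\le\chi_j\le1$ and $\chi_j=1$ in $B_{5r_j}(x_j)$. Given blocks $Y_j$ with parameters $(s_j,A_j)$, where $s_j\in S'$, put
$$
Z_j(x):=\frac{r_j^{2\beta}}{A_j}\,Y_j\Big(\frac{x-x_j}{r_j}\Big),\qquad H_j(x):=\frac{r_j^{2\beta-2s_j}}{A_j}\,h_{s_j}\Big(\frac{x-x_j}{r_j}\Big).
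$$
Then $Z_j$ is supported in $B_{4r_j}(x_j)$ and solves
\begin{equation}\label{Zj}
\min\{Z_j,\ \cl^{s_j}Z_j+H_j,\ \cl^\beta Z_j+1\}=0.
\end{equation}
If $A_j$ exceeds a threshold, which does not depend on $s_j$ or on the block, then
\begin{equation}\label{small}
\|Z_j\|_\infty+\|\chi_jH_j\|_{C^j}+\sup_{0<s\le\beta}\|(1-\chi_j)\cl^sZ_j\|_{C^j}\le2^{-j}.
\end{equation}

If $2\beta<1+\sigma$, we first choose $s_j\in S'$ with $s_j\to\sigma$. We then take $A_j$ large and use Example 1. If $2\beta\ge1+\sigma$, we first choose $A_j\ge N_2$ large. The integral in \eqref{big} is at least $c\int_0^{1/2}\tau^{s-2\beta}d\tau$, and $\sigma\le2\beta-1<\beta$. Since $\sigma=\inf S'$, there is $s_j\in S'$, $s_j<\beta$, such that \eqref{big} holds with $N=A_j$. In this case, we use Example 2.

We next observe that
\begin{equation}\label{sub}
\cl^sZ_j\ge-2\quad\mbox{for }\,0<s<\beta.
\end{equation}
Indeed, $V:=Z_j\md$ satisfies $0\le V\le1$ and $\cl^\beta V\ge-1$. Hence $V-e^{-\tau\cl^\beta}V\ge-\min\{\tau,1\}$. With $\theta:=s/\beta$, the subordination formula gives
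$$
\cl^sV=\frac{\theta}{\Gamma(1-\theta)}\int_0^\infty\big(V-e^{-\tau\cl^\beta}V\big)\frac{d\tau}{\tau^{1+\theta}}\ge-\frac1{\Gamma(2-\theta)}\ge-2.
$$

Let $z:=\sum_jZ_j\in C_c(\R^n)$. Put $d_\beta:=1$, $d_s:=2$ for $s<\beta$, $g_0:=0$, and
$$
g_s:=d_s+\sum_{j:\,s_j=s}\chi_j(H_j-d_s)-\sum_j(1-\chi_j)\cl^sZ_j\qquad\mbox{for }\,s\in S'.
$$
By \eqref{small}, these functions are smooth, uniformly in $s$. Moreover,
$$
\cl^sz+g_s=\sum_{j:\,s_j=s}\chi_j(\cl^sZ_j+H_j)+\sum_{j:\,s_j\ne s}\chi_j(\cl^sZ_j+d_s)+d_s\Big(1-\sum_j\chi_j\Big),
$$
which is nonnegative by \eqref{Zj} and \eqref{sub}. So $z$ is a supersolution to
\begin{equation}\label{glued}
\inf_{s\in S'\cup\{0\}}\{\cl^sz+g_s\}=0\quad\mbox{in }\,\R^n.
\end{equation}
It is also a subsolution. Where $z=0$, this is due to the term $s=0$. If $\phi$ touches $z$ from above at a point where $Z_j>0$, then $\phi-(z-Z_j)$ touches $Z_j$ from above. At that point, $\cl^s(z-Z_j)+g_s$ equals $H_j$ for $s=s_j$, and it equals $1$ for $s=\beta\ne s_j$. So the required inequality follows from \eqref{two} in the first case, and from \eqref{Zj} in the second.

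Finally, let $u$ be the convolution of $z$ with the integrable kernel whose Fourier transform is $(1-\zeta(\xi))|\xi|^{-2a}$. Then $u$ is bounded and uniformly continuous, and $\cl^au=z-v$ with a Schwartz function $v$. Put $f_{a+s}:=g_s+\cl^sv$ for $s\in S'\cup\{0\}$. By \eqref{glued}, (V3) and Lemma \ref{L:red}(ii), $u$ solves \eqref{B} in $\R^n$.

If $2\beta<1+\sigma$, then $z$ is not of class $\cz^\gamma$ near $0$ for any $\gamma>1+\sigma$. Since $\gamma(S)=1+\sigma+2a$, \eqref{lift} gives {\bf (i)}. The other case, $2\beta\ge1+\sigma$, is that of {\bf (ii)}. There, $\cl^bu+f_b=\cl^\beta z+g_\beta$. This function equals $1$ on the complement of $\{0\}\cup\bigcup_j{\rm supp}\,\chi_j$, an open set that accumulates at $0$. By \eqref{dip}, it is less than $1/2$ on a subset of positive measure of each ball $B_{5r_j}(x_j)$. This proves {\bf (ii)}, and {\bf (i)} follows since now $\gamma(S)=2b$. \qed

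\section{Existence and optimality conditions}

\noindent
We return to {\bf (AP)}. A {\em strategy} is a measurable family $(m_t)_{t\ge0}$ of probability measures on $\T^n\times S$ that satisfies \eqref{state} in the sense that
$$
\int\phi\,dy_T-\int\phi\,dy_0=-\int_0^T\!\!\int\cl^s\phi(x)\,dm_t(x,s)\,dt
$$
for all $\phi\in C^\infty(\T^n)$ and $T>0$. It is {\em stationary} if $m_t=m$ does not depend on $t$. The reduction to stationary strategies and the duality below are standard in ergodic control (cf.\ \cite{St}). The pointwise rule in part {\bf (iii)} is what requires Theorem \ref{T:main}.

\begin{theorem}\label{T:opt}
{\bf (i)} Problem {\bf (AP)} has an optimal strategy that is stationary.

\noindent{\bf (ii)} Let $m$ be a stationary strategy with marginal $y$, and put
$$
f_s:=\varrho*(\varrho*y-y_Q)+\vp(\cdot,s).
$$
There is a unique $c\in\R$ such that $\inf_{s\in S}\{\cl^su+f_s\}=c$ has a periodic solution $u$, and every such solution belongs to $\cz^{\gamma(S)}(\T^n)$. The strategy $m$ is optimal if and only if $\int f_s(x)\,dm=c$.

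\noindent{\bf (iii)} Let $2b<1+a+a'$. Then $m$ is optimal if and only if
\begin{equation}\label{rule}
\cl^su(x)+f_s(x)=\min_{s'\in S}\big\{\cl^{s'}u(x)+f_{s'}(x)\big\}\quad\mbox{for all }\,(x,s)\in{\rm supp}\,m.
\end{equation}
\end{theorem}

\pf{Proof} {\bf (i)}: The stationary strategies form a convex and weakly compact set $\mathcal M$, which contains $dx\otimes\delta_a$. The integrand in \eqref{cost} is a convex and weakly continuous function of $m_t$, so it has a minimum on $\mathcal M$. For any strategy, all weak limit points of the averages $\frac1T\int_0^Tm_t\,dt$ as $T\to\infty$ belong to $\mathcal M$. By Jensen's inequality, its cost is at least that minimum.

{\bf (ii)}: For $0<s\le\beta:=b-a$, let $K_s^{\rm per}(y):=\sum_{k\in\Z^n}K_s(y+k)$, and let $K_0^{\rm per}:=1$. By \eqref{tail}, these kernels have a common lower bound $c_0>0$. For periodic $\phi$ with mean value $\overline\phi$, put
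\begin{align*}
\widetilde M_s\phi(x)&:=c_0\phi(x)+{\rm P.V.}\int_{\T^n}\big(\phi(x)-\phi(x+y)\big)\big(K_s^{\rm per}(y)-c_0\big)\,dy\\
&\phantom{:}=\cl^s(\phi-\overline\phi)(x)+c_0\overline\phi.
\end{align*}
Since the kernels are nonnegative, (V1), (V2) and Lemma \ref{L:per} hold on the torus, with the same proofs, for the equation $\inf_{s\in S}\{\widetilde M_{s-a}Z+f_s\}=0$. Large constants are strict supersolutions, and every supersolution is at least $-\|f_a\|_\infty/c_0$. Hence there is a periodic solution $Z$.

Put $z:=Z-\overline Z$ and $c:=-c_0\overline Z$. Then $z$ solves $\inf_s\{\cl^{s-a}z+f_s\}=c$ in $\R^n$. Indeed, it is a supersolution by (V1). If $\phi$ touches $z$ from above at $x_0$, we test $Z$ with the sum of $Z$ and the periodization of $(\phi-z)\,\zeta((\cdot-x_0)/r)$, and let $r\to0$. Since $z$ has mean value zero, there is a continuous periodic $u$ with $\cl^au=z$. It is the desired solution, by Lemma \ref{L:red}(ii).

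Now let $(u,c)$ be any periodic solution. Its regularity follows from Theorem \ref{T:main}. The minimax theorem, applied to $\int(\cl^s\phi+f_s)\,dm'$ with $m'$ ranging over all probability measures, gives
$$
\min_{m'\in\mathcal M}\int f_s(x)\,dm'=\sup_{\phi\in C^\infty(\T^n)}\ \min_{\T^n\times S}\big(\cl^s\phi+f_s\big).
$$
The right-hand side is at most $c$, because $\phi$ plus a constant touches $u$ from above. It is at least $c$, as we see by taking $\phi=u\md$ and letting $\delta\to0$. So $c$ is unique and equals the left-hand side. Finally, $f$ is the derivative at $m$ of the convex cost on $\mathcal M$. Hence $m$ is optimal if and only if it minimizes $\int f_s(x)\,dm'$ over $\mathcal M$.

{\bf (iii)}: By Theorem \ref{T:main}, the function $(x,s)\mapsto\cl^su(x)$ is continuous and is the uniform limit of $\cl^su\md$. Thus $\int\cl^su\,dm=0$, and the condition in {\bf (ii)} reads $\int(\cl^su+f_s-c)\,dm=0$. The integrand is continuous, and its minimum over $s$ is zero for every $x$. So this condition is equivalent to \eqref{rule}. \qed

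\hd{Remark:} On a finite time interval, the equation \eqref{B} is replaced by its parabolic counterpart. The solutions in Theorem \ref{T:sharp} are stationary solutions to that equation, so their lack of regularity persists there. The time derivative, however, destroys the factorization used in Section 2, and we leave the optimal parabolic exponent open.

\end{document}
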